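\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,parskip}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{reduction}{Reduction}
\newtheorem{transformation}{Instance Transformation}
\newtheorem{algo}{Algorithm}
\newcommand{\tww}{\operatorname{tww}}
\newcommand{\calP}{\mathcal P}

\title{Twin-Width: Polynomial and Exponential\\ Hardness of Approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study \emph{Twin-Width}: given an $n$-vertex graph, merge its vertices into a single part, two parts at a time, while keeping every part non-homogeneous with as few other parts as possible. Earlier work excluded approximation ratios below $5/4$. We prove that, unless $\mathsf P=\mathsf{NP}$, no polynomial-time algorithm achieves ratio $n^{1/15-\varepsilon}$ for any fixed $\varepsilon>0$. We also prove an exponential gap at constant width: for every even $K\ge18$, it is NP-hard to distinguish twin-width at most $23K$ from twin-width at least $2^{K/2}$. Hence, unless $\mathsf P=\mathsf{NP}$, even time $n^{g(d)}$ does not suffice to find a contraction sequence of width $2^{o(d)}$ in a graph of twin-width $d$. On the algorithmic side, we give a simple $O(n^{2/3})$-approximation, so the best polynomial-time ratio is $n^{\Theta(1)}$.
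\end{abstract}

\tableofcontents

\section{Introduction}

Many hard graph problems become tractable once a good decomposition of the input is available. \emph{Twin-width}, introduced by Bonnet, Kim, Thomass\'e and Watrigant~\cite{tww1}, measures the quality of a decomposition called a \emph{contraction sequence}. It is bounded on planar graphs, on proper minor-closed classes, and on graphs of bounded clique-width. Given a contraction sequence of bounded width, any fixed first-order property can be tested in linear time~\cite{tww1}. This theorem takes the sequence as part of its input, which raises the central algorithmic question of the area: how good a sequence can be found efficiently?

We consider the two usual forms of this question. The first asks for the best ratio achievable in polynomial time. The second assumes that the twin-width is at most a fixed number $d$, and asks for a sequence of width $f(d)$ in time polynomial for each $d$. For treewidth, the second form has a positive answer with $f$ linear.

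Berg\'e, Bonnet and D\'epr\'es~\cite{bbd} proved that deciding whether the twin-width is at most $4$ is NP-complete. This excludes ratios below $5/4$, which to our knowledge was the strongest lower bound for either form of the question. When the input carries a linear order as part of its structure, Bonnet et al.~\cite{tww4} give a fixed-parameter approximation with an exponential function $f$. Very recently, Bonnet~\cite{bonnet} ruled out polynomial-time constant-factor approximations for treewidth, clique-width, rank-width and several related parameters.

Our main results give strong lower bounds for both forms. Theorem~\ref{thm:poly} shows that approximating twin-width within $n^{1/15-\varepsilon}$ is NP-hard, so no constant or polylogarithmic ratio is possible unless $\mathsf P=\mathsf{NP}$. Theorem~\ref{thm:exp} shows that it is NP-hard to distinguish twin-width at most $d$ from twin-width at least $2^{d/46}$, for infinitely many constants $d$. It therefore excludes every linear, polynomial or subexponential $f$. Theorem~\ref{thm:alg} complements these bounds with an elementary algorithm that finds a sequence of width $O(n^{2/3}d^{1/3})$.

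The amplification resembles that of the hardness proof for tokenization by Bastan, He, Pavan and Vinodchandran~\cite{bhpv}, whose language of phases we borrow. They expand each letter of an exact NP-hard instance into many \emph{phases}. A cheap solution can spoil only some phases, and an unspoiled phase decodes to an exact solution. We expand each symbol of a formula into large vertex sets, so that a cheap contraction sequence must stay aligned with the encoding. We then repeat each variable in many phases, and one good phase shows that the decoded assignment is consistent. Theorem~\ref{thm:exp} keeps the expansion and the alignment argument, but enforces consistency by a counting gadget.

We use several earlier ideas. Propagating truth values by contractions, with the output releasing the rest of the graph, is the architecture of~\cite{bbd}, whose gadgets are tuned to the threshold $4$. That a few vertices can force exponentially many parts underlies the separation of Bonnet and D\'epr\'es~\cite{bd}. Our decoding of Label Cover is in the style of the promise problems of Austrin, Guruswami and H\aa stad~\cite{agh}.

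We do not settle the second form of the question for arbitrary $f$. An algorithm with $f(d)=2^{O(d)}$, or with faster-growing $f$, is consistent with our results.

\section{Preliminaries and model definitions}

\subsection{Twin-Width}

Graphs are finite and simple, and $[k]=\{1,\dots,k\}$. Two disjoint vertex sets are \emph{mixed} if there is both an edge and a non-edge between them, and \emph{homogeneous} otherwise. In a partition of the vertices, the \emph{red neighbors} of a part are the parts mixed with it. Their number is its \emph{red degree}. A vertex $z\notin\{x,y\}$ \emph{distinguishes} $x$ and $y$ if it is adjacent to exactly one of them. Two parts are mixed exactly when a vertex of one distinguishes two vertices of the other.

\begin{definition}[Twin-Width (TW)]
A \emph{contraction sequence} of $G$ is a sequence of partitions of $V(G)$ that starts with the singletons, ends with one part, and merges two parts at each step. Its \emph{width} is the largest red degree that occurs in it. The \emph{twin-width} $\tww(G)$ is the minimum width of a contraction sequence. The problem TW asks for a sequence of minimum width.
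\end{definition}

The width of a given sequence is computable in polynomial time. Restricting a sequence shows that an induced subgraph of $G$ has twin-width at most $\tww(G)$. From a partition with $p$ parts, arbitrary further merges keep all red degrees below $p$. To \emph{fuse} a union of current parts means to merge these parts, one at a time, into a single growing part.

An \emph{XP $f$-approximation} receives $G$ and $d\ge\tww(G)$ and returns a sequence of width at most $f(d)$. Its running time must be polynomial for each fixed $d$. Fixed-parameter algorithms are a special case.

\subsection{Relevant Definitions for the Hardness Proofs}

The first proof starts from 3SAT with three distinct literals in each clause. The second starts from Label Cover and passes through a promise problem on circuits.

\begin{definition}[Label Cover (LC)]
An instance consists of a bipartite graph without isolated vertices, a finite alphabet $\Sigma$, and a map $\pi_{uv}:\Sigma\to\Sigma$ for each edge from a left vertex $u$ to a right vertex $v$. A labeling $\sigma$ of the vertices by $\Sigma$ \emph{satisfies} this edge if $\pi_{uv}(\sigma(u))=\sigma(v)$.
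\end{definition}

\begin{theorem}[\cite{almss,raz}]\label{thm:lc}
For every $\delta>0$ there is a fixed alphabet $\Sigma$ for which it is NP-hard to distinguish LC instances in which some labeling satisfies all edges from those in which every labeling satisfies at most a $\delta$ fraction of the edges.
\end{theorem}

\begin{definition}[Pooled Circuit (PC$_K$)]
Fix an even $K\ge4$ and let $\Delta=2^{K/2+1}$. An instance is an acyclic circuit with one output. Its input nodes, called \emph{tickets}, are partitioned into \emph{pools} of size $\Delta$. Every other node reads distinct nodes and is a \emph{buffer} (which copies one input), an AND of two inputs, or a \emph{promise gate} with $K$ inputs.

In the \emph{strict} evaluation, a promise gate is true if at least $K-1$ of its inputs are true. In the \emph{lax} evaluation, it is true if at least one is. We must distinguish the following cases.
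\begin{itemize}
\item \textbf{YES:} some choice of exactly one true ticket per pool makes the output strictly true.
\item \textbf{NO:} every set of true tickets that makes the output laxly true contains an entire pool.
\end{itemize}
\end{definition}

\section{Approximating Twin-Width}

\subsection{Hardness of approximation}

The proof has two steps. We first give a general transformation that forces a sequence of small width to respect prescribed vertex sets, called boxes, until certain boxes have been contracted. We then encode a formula so that contracting those boxes requires a satisfying assignment.

\begin{transformation}[Locking]\label{tr:lock}
We are given a graph, a partition of its vertices into \emph{boxes}, a partition of the boxes into \emph{sites}, and integers $r,t\ge2$. Each site has at most $2^{t-2}$ boxes. Some boxes are designated as \emph{keys}, each with an \emph{index} in $[r]$.

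Do the following for each site. Give its boxes distinct labels $\lambda(B)\in\{0,1\}^t$ whose first two bits are $1$. Add $t$ cliques $U_1,\dots,U_t$ of new \emph{lock vertices}, each clique a copy of $\{0,1\}^r$. Join $y\in U_k$ to all vertices of a box $B$ of this site if
\[
\begin{cases}
\lambda(B)_k=1,&\text{when $B$ is not a key},\\
\lambda(B)_k\oplus y_j=1,&\text{when $B$ is a key of index $j$}.
\end{cases}
\]
No other edges are added.
\end{transformation}

Each lock vertex is homogeneous with each box. Moreover, each lock clique as a whole is homogeneous with each box other than the keys of its site.

\begin{lemma}[Alignment]\label{lem:align}
Every contraction sequence of the locked graph of width at most $D<2^{r-1}$ contains a partition $\calP$ with the following properties.
\begin{enumerate}[label=(\alph*)]
\item Every part is a single lock vertex or is contained in a box.
\item For some site and some $j\in[r]$, every key of index $j$ in that site is divided into at most $D$ parts.
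\end{enumerate}
\end{lemma}

The proof is in Appendix~\ref{app:align}.

The idea of the encoding is as follows. A literal or gate is represented by $M\times M$ arrays, and it counts as true once one of its arrays has few parts. Two vertices of an OR gate can be merged cheaply only if one of its inputs is true. Each variable also has $M$ further arrays, one per phase. Making the positive literal true forces a typical phase to be contracted along rows, and making the negative literal true forces it to be contracted along columns. If both happen, some phase contains a very large part, and that part has too many red neighbors.

\begin{reduction}[3SAT to TW]\label{red:sat}
Let $\varphi$ have $N$ variables and clauses in total, and let $M=2^h\ge\max\{4,N\}$. Put $Q=\{0,1\}^h\times\{0,1\}^h$. A \emph{row} of $Q$ fixes the first coordinate and a \emph{column} fixes the second.

\emph{Nodes.} There is a node for each of the two literals of each variable. A clause $\ell_1\vee\ell_2\vee\ell_3$ has two OR gates: an inner gate with inputs $(\ell_1,\ell_2)$, and an outer gate whose inputs are the inner gate and $\ell_3$. Each node $\nu$ has $2h$ \emph{blocks} $B_{\nu,1},\dots,B_{\nu,2h}$, each a copy of $Q$.

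\emph{Gates.} Let $\nu$ have inputs $(\alpha,\beta)$, and let $j\in[h]$. A vertex $(a,b)$ of any block of $\nu$ is joined to all of $B_{\alpha,j}$ if $a_j=1$, and to all of $B_{\beta,j}$ if $b_j=1$.

\emph{Variables.} A variable $v$ has \emph{phases} $X_{v,1},\dots,X_{v,M}$ and a set $P_v$, all copies of $Q$. Each vertex of each phase is joined to the vertex with the same coordinates in $P_v$, and in every block of $v$ and of $\neg v$.

\emph{Locking.} The boxes are:
\begin{itemize}
\item the blocks of the gates;
\item the rows of the blocks of positive literals, and the columns of the blocks of negative literals;
\item the phases, and the single vertices of the sets $P_v$.
\end{itemize}
There are at most $N(4hM+M+M^2)\le4M^3$ boxes, and they form one site. For each outer gate $\nu$, the block $B_{\nu,j}$ is a key of index $j$. Apply Transformation~\ref{tr:lock} with $r=2h$ and $t=3h+4$, and call the result $G_{\varphi,M}$.
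\end{reduction}

\begin{proposition}\label{prop:poly}
The graph $G_{\varphi,M}$ has at most $10hNM^3$ vertices, and
\begin{align*}
\varphi\text{ satisfiable}&\implies\tww(G_{\varphi,M})\le10hNM,\\
\varphi\text{ unsatisfiable}&\implies\tww(G_{\varphi,M})\ge M^{6/5}.
\end{align*}
\end{proposition}

The proof is in Appendix~\ref{app:poly}. It remains to choose the number of phases.

\begin{theorem}[Hardness of approximation]\label{thm:poly}
Fix $\varepsilon\in(0,1/15)$. Unless $\mathsf P=\mathsf{NP}$, no polynomial-time algorithm approximates the twin-width of $n$-vertex graphs within a factor of $n^{1/15-\varepsilon}$.
\end{theorem}

\begin{proof}
Let $q=\lceil1/\varepsilon\rceil$, and let $M$ be the least power of two that is at least $\max\{4,N^q\}$. The reduction then takes polynomial time. Small formulas can be solved directly, so assume that $10h\le M^{1/q}$. Then $10hN\le M^{2/q}$ and $n\le M^{3+2/q}$.

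If $\varphi$ is satisfiable, an algorithm with the stated ratio returns width at most
\[
n^{1/15-\varepsilon}\cdot10hNM
\le M^{(3+2/q)(1/15-\varepsilon)+1+2/q}
\le M^{6/5-3\varepsilon+32/(15q)}<M^{6/5}.
\]
If $\varphi$ is unsatisfiable, every sequence has width at least $M^{6/5}$. Comparing the returned width with $M^{6/5}$ therefore decides 3SAT.
\end{proof}

\subsection{Hardness at bounded width}

In Proposition~\ref{prop:poly} the two widths are polynomially related and grow with the formula. To obtain an exponential gap between constants, we make three changes.

First, blocks become cubes $\{0,1\}^K$ in which each input controls some coordinates. One uncontracted input of a promise gate then leaves two parts, whereas $K$ uncontracted inputs leave $2^K$. Second, consistency is enforced by vertices whose red degree counts the true tickets of a pool. Third, we place the circuit on a grid and lock each node separately, so that the width does not depend on the size of the instance.

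\begin{reduction}[LC to PC$_K$]\label{red:lc}
Take an LC instance from Theorem~\ref{thm:lc} with $\delta<1/(K^2\Delta)$. For every right vertex $v$ and every map $f:\Sigma\to[\Delta]$, create a pool with tickets $\tau(v,f,1),\dots,\tau(v,f,\Delta)$. For nonempty $S\subseteq\Sigma$, define
\[
y(v,S)=\bigwedge_{(f,i):\,f(S)=\{i\}}\tau(v,f,i).
\]
For every left vertex $u$ and nonempty $T\subseteq\Sigma$, define a node $z(u,T)$ as follows.
\begin{itemize}
\item If $|T|<K$, it is the AND of $y(v,\pi_{uv}(T))$ over all edges $uv$.
\item If $|T|\ge K$, fix distinct $a_1,\dots,a_K\in T$. Then $z(u,T)$ is a promise gate with inputs $z(u,T\setminus\{a_j\})$, $j\in[K]$.
\end{itemize}
The output is the AND of $z(u,\Sigma)$ over all left vertices $u$. Conjunctions are implemented by trees of binary ANDs, or by a buffer if there is only one term.
\end{reduction}

\begin{lemma}\label{lem:pc}
For every fixed even $K\ge4$, the problem PC$_K$ is NP-hard.
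\end{lemma}

The proof is in Appendix~\ref{app:pc}.

\begin{transformation}[PC$_K$ instance to TW instance]\label{tr:grid}
List the nodes of the circuit as $\nu_1,\dots,\nu_I$ in topological order. The tickets come first, pool by pool, and $\nu_I$ is the output. (Gates on which the output does not depend may be discarded.)

\emph{Layout.} We use \emph{cells} $(i,c)$ with row $1\le i\le I$ and column $0\le c\le i$. Two cells are \emph{close} if they differ by at most one in each coordinate. Place $\nu_i$ in $(i,0)$ and replace the wires by chains of buffers.
\begin{itemize}
\item An outgoing chain reads $\nu_i$ and visits $(i,1),\dots,(i,i),(i+1,i),\dots,(I,i)$.
\item For each input $\nu_c$ of $\nu_i$, an incoming chain reads the buffer of the outgoing chain of $\nu_c$ in $(i,c)$. It visits $(i,c),(i,c-1),\dots,(i,1)$, and its last buffer replaces $\nu_c$ as an input of $\nu_i$.
\end{itemize}
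Call all nodes so far \emph{main} nodes. Each cell contains between $1$ and $K+2$ of them. Each main node reads only nodes in close cells, in its own row or the preceding one.

\emph{Echoes.} List the main nodes cell by cell, starting with $\nu_I$. Traverse the rows $I,I-1,\dots,1$, alternately in increasing and decreasing column order, so that consecutive nodes lie in close cells. For each main node $\nu$, add a buffer $\nu^*$, its \emph{echo}, in the same cell. The first echo reads $\nu_I$, and every later echo reads the preceding echo. Each main node is now read by at most two nodes, and each echo by at most one.

\emph{Graph.} Each pool has $K$ vertices $w_1,\dots,w_K$, called its \emph{hubs}. Each node $\nu$ has $K$ blocks $B_{\nu,1},\dots,B_{\nu,K}$, each a copy of $\{0,1\}^K$. These blocks share $K$ \emph{sources} $S_1,\dots,S_K$, defined by
\[
S_j=\begin{cases}
\{w_j\}&\text{for a ticket, using the hubs of its pool},\\
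B_{\alpha,j}&\text{for a buffer reading }\alpha,\\
B_{\alpha,j}\text{ if }j\le K/2,\ \ B_{\beta,j}\text{ otherwise}&\text{for an AND of }\alpha,\beta,\\
B_{\alpha_j,1}&\text{for a promise gate reading }\alpha_1,\dots,\alpha_K.
\end{cases}
\]
A vertex $x$ of any block of $\nu$ is joined to all of $S_j$ if $x_j=1$.

\emph{Locking.} The boxes are the blocks and the single hubs. Each main node $\nu$ has a site, consisting of the blocks of $\nu$ and $\nu^*$. If $\nu$ is the last ticket of a pool, its site also contains the hubs of that pool. The block $B_{\nu^*,j}$ is a key of index $j$. Each site has at most $3K$ boxes. Apply Transformation~\ref{tr:lock} with $r=K$ and $t=K+4$, and call the result $G$.
\end{transformation}

\begin{proposition}\label{prop:exp}
Transformation~\ref{tr:grid} satisfies
\[
\textbf{YES}\implies\tww(G)\le23K,\qquad
\textbf{NO}\implies\tww(G)\ge2^{K/2}.
\]
\end{proposition}

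The proof is in Appendix~\ref{app:exp}.

\begin{theorem}[Exponential gap]\label{thm:exp}
For every even $K\ge18$, it is NP-hard to distinguish graphs of twin-width at most $23K$ from graphs of twin-width at least $2^{K/2}$. Consequently, unless $\mathsf P=\mathsf{NP}$, twin-width has no XP $f$-approximation with $f(d)=2^{o(d)}$.
\end{theorem}

\begin{proof}
For fixed $K$, Transformation~\ref{tr:grid} takes polynomial time, and $23K<2^{K/2}$ when $K\ge18$. The first statement follows from Lemma~\ref{lem:pc} and Proposition~\ref{prop:exp}.

If $f(d)=2^{o(d)}$, fix an even $K\ge18$ with $f(23K)<2^{K/2}$. Run the supposed algorithm with $d=23K$, stopping it at its polynomial time bound. Accept exactly when it returns a sequence of width below $2^{K/2}$. This separates the two cases in polynomial time.
\end{proof}

\subsection{An approximation algorithm}

The algorithm repeatedly fuses a small set of vertices with similar neighborhoods. Similarity is measured only among the vertices that are still singletons.

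\begin{algo}[Greedy clustering]\label{alg:greedy}
For each $d\in[n-1]$, let $s=\lceil(n/d)^{1/3}\rceil$ and $A=V(G)$, and proceed as follows.
\begin{enumerate}
\item While $|A|\ge s$, look for a set $S\subseteq A$ of size $s$ and a vertex $x\in S$ such that each $y\in S\setminus\{x\}$ is distinguished from $x$ by at most $(d+2)s$ vertices of $A$. If there is none, abandon this $d$. Otherwise fuse $S$, starting from $x$, and remove $S$ from $A$.
\item Merge the remaining parts arbitrarily.
\end{enumerate}
Return the best sequence found.
\end{algo}

\subsection{Analysis}

\begin{theorem}\label{thm:alg}
Algorithm~\ref{alg:greedy} runs in polynomial time. If $\tww(G)=d\ge1$, it returns a sequence of width at most $13\,n^{2/3}d^{1/3}$.
\end{theorem}

\begin{proof}
The search in Step 1 only requires counting distinguishing vertices for all pairs, so it takes polynomial time. Consider the run with $d=\tww(G)$, and note that $s\ge2$.

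The search always succeeds. Take a sequence of width at most $d$ for $G[A]$, and let $Z$ be its first part of size at least $s$. Then $|Z|<2s$, and all other parts at that moment have size below $s$. A vertex of $A$ that distinguishes two vertices of $Z$ lies in $Z$ or in one of its at most $d$ red neighbors. There are at most $(d+2)s$ such vertices, so any $s$ vertices of $Z$ can serve as $S$.

During Step 1 there are at most $n/s$ non-singleton parts, and two singletons are never mixed. Consider a non-singleton part grown from $x$ inside $S$. A singleton mixed with it belonged to $A$ when $S$ was chosen, and it distinguishes $x$ from some vertex of $S$. There are at most $(d+2)s^2$ such singletons. Step 2 starts with at most $n/s+s$ parts. Since $(n/d)^{1/3}\le s\le2(n/d)^{1/3}$, the width is at most
\[
n/s+(d+2)s^2\le13\,n^{2/3}d^{1/3}.\qedhere
\]
\end{proof}

Graphs of twin-width $0$ are contracted optimally by repeatedly merging twins. We thus obtain an $O(n^{2/3})$-approximation on all graphs. With Theorem~\ref{thm:poly}, this places the exponent of the best polynomial-time ratio between $1/15$ and $2/3$, unless $\mathsf P=\mathsf{NP}$.

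\paragraph{AI Disclosure.} This paper was written by an AI system. Its proofs have not been checked by a human referee or a proof assistant.

\begin{thebibliography}{9}
\bibitem{almss} S.~Arora, C.~Lund, R.~Motwani, M.~Sudan, and M.~Szegedy. Proof verification and the hardness of approximation problems. \emph{J. ACM}, 45(3), 1998.
\bibitem{agh} P.~Austrin, V.~Guruswami, and J.~H\aa stad. $(2+\varepsilon)$-Sat is NP-hard. \emph{SIAM J. Comput.}, 46(5), 2017.
\bibitem{bhpv} A.~Bastan, X.~He, A.~Pavan, and N.~V. Vinodchandran. Tokenization: Hardness and bicriteria approximation algorithms. arXiv:2611.15074, 2026.
\bibitem{bbd} P.~Berg\'e, \'E.~Bonnet, and H.~D\'epr\'es. Deciding twin-width at most 4 is NP-complete. In \emph{ICALP}, 2022.
\bibitem{bonnet} \'E.~Bonnet. Constant-factor hardness of treewidth and related parameters. arXiv:2612.04558, 2026.
\bibitem{bd} \'E.~Bonnet and H.~D\'epr\'es. Twin-width can be exponential in treewidth. \emph{J. Combin. Theory Ser. B}, 161, 2023.
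\bibitem{tww4} \'E.~Bonnet, U.~Giocanti, P.~Ossona de Mendez, P.~Simon, S.~Thomass\'e, and S.~Toru\'nczyk. Twin-width IV: Ordered graphs and matrices. \emph{J. ACM}, 71(3), 2024.
\bibitem{tww1} \'E.~Bonnet, E.~J. Kim, S.~Thomass\'e, and R.~Watrigant. Twin-width I: Tractable FO model checking. \emph{J. ACM}, 69(1), 2022.
\bibitem{raz} R.~Raz. A parallel repetition theorem. \emph{SIAM J. Comput.}, 27(3), 1998.
\end{thebibliography}

\appendix

\section{Proof of Lemma~\ref{lem:align}}\label{app:align}

We first show that two vertices $x,x'$ that share neither a box nor a lock clique are distinguished by at least $2^{r-1}$ lock vertices.

\emph{Case 1: they lie in different boxes of one site.} Suppose that both boxes are non-keys, or that both are keys of the same index. Their labels differ in some position $k$, and every vertex of $U_k$ distinguishes $x$ and $x'$. Otherwise, $y\in U_1$ distinguishes them exactly when $y_j=1$ (one key, of index $j$) or $y_j\oplus y_{j'}=1$ (two keys, of indices $j\ne j'$). This holds for half of $U_1$.

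\emph{Case 2: $x$ lies in a box, and $x'$ is a lock vertex or lies in another site.} The vertex $x$ is adjacent to at least half of each of the cliques $U_1,U_2$ of its site. At least one of these cliques contains neither $x'$ nor a neighbor of $x'$.

\emph{Case 3: they lie in different lock cliques.} The other $2^r-1$ vertices in the clique of $x$ distinguish them.

Let $\calP$ be the last partition of the sequence in which all lock vertices are singletons. A part of $\calP$ meeting two boxes would have at least $2^{r-1}>D$ red neighbors. This proves (a).

The next step merges a lock vertex $x$ with a part $Z$. Pick $x'\in Z$. By (a), all lock vertices outside $\{x,x'\}$ remain singletons after this step. The three cases therefore force $x'$ to lie in the clique of $x$. The strings $x$ and $x'$ differ in some coordinate $j$. Every vertex of every key of index $j$ in their site distinguishes them. So each part of $\calP$ in such a key is a red neighbor of $\{x,x'\}$, which proves (b).\qed

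\section{Proof of Proposition~\ref{prop:poly}}\label{app:poly}

Let $X_v$ be the union of the phases of $v$. In this appendix, a \emph{group} is a block, a set $X_v$, a set $P_v$, or a lock clique. The number of groups is at most $4hN+2N+3h+4\le10hN$. Each has at most $M^3$ vertices, which gives the size bound.

\subsection*{Unsatisfiable formulas}

Suppose that some sequence has width below $M^{6/5}$. We construct a satisfying assignment. Let $D$ be the maximum of this width and $M$. Since $M\ge4$,
\[
M\le D<M^{6/5}\le M^2/2=2^{r-1}.
\]
Fix the partition $\calP$ from Lemma~\ref{lem:align}. Call a node \emph{open} if one of its blocks is divided into at most $D$ parts of $\calP$. By property (b), all outer gates are open.

\begin{lemma}\label{lem:or}
An open gate has an open input.
\end{lemma}

\begin{proof}
Let the inputs be $(\alpha,\beta)$. A block has $M^2>D$ vertices, so some part in a block of the gate contains distinct vertices $(a,b)$ and $(a',b')$. If $a_j\ne a'_j$, every vertex of $B_{\alpha,j}$ distinguishes them. All parts of $B_{\alpha,j}$ are then red neighbors of one part, so $\alpha$ is open. If $b\ne b'$, the same argument applies to $\beta$.
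\end{proof}

\begin{lemma}[A good phase]\label{lem:phase}
The literals $v$ and $\neg v$ are not both open.
\end{lemma}

\begin{proof}
Suppose that a block $B^+$ of $v$ and a block $B^-$ of $\neg v$ each have at most $D$ parts. A \emph{contact} is a pair $(S,Z)$ of parts joined by at least one edge, where $S\subseteq B^+\cup B^-$ and $Z\subseteq X_v$.

Each $S$ is in at most $D$ contacts. If $S$ is a singleton, it has only $M\le D$ neighbors in $X_v$. If $|S|\ge2$, each of its contacts is a mixed pair, because a vertex of $X_v$ has exactly one neighbor in the block containing $S$. So there are at most $2D^2$ contacts in total.

Each part in $X_v$ lies in one phase. Call a phase \emph{bad} if its parts are in at least $2M^2/\sqrt D$ contacts. The number of bad phases is at most $D^{5/2}/M^2<M$, so some phase is good.

Let $Z$ be a part of a good phase that meets $\rho$ rows and $\gamma$ columns. The parts of $B^+$ lie in rows and those of $B^-$ lie in columns. Hence $Z$ is in at least
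\[
\rho+\gamma\ge2\sqrt{\rho\gamma}\ge2\sqrt{|Z|}
\]
contacts. If all parts of the phase had size at most $D$, they would be in at least $\sum_Z2|Z|/\sqrt D=2M^2/\sqrt D$ contacts. As the phase is good, it has a part $Z$ with $|Z|>D$.

The $|Z|$ neighbors of $Z$ in $P_v$ are singleton parts, since each is a box. Each of them is adjacent to exactly one vertex of $Z$. So $Z$ has more than $D$ red neighbors, a contradiction.
\end{proof}

By Lemma~\ref{lem:or}, every clause contains an open literal. By Lemma~\ref{lem:phase}, some assignment makes all open literals true. Thus $\varphi$ is satisfiable.

\subsection*{Satisfiable formulas}

Fix a satisfying assignment and evaluate the gates. The \emph{lines} of a variable are the rows of $Q$ if it is true, and the columns otherwise. A block is \emph{reduced} once its parts are its $M$ rows or its $M$ columns. Perform these steps.
\begin{enumerate}
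\item For each variable, fuse each line in each phase. Then fuse each box in the blocks of its true literal.
\item Process the true gates in topological order. If the first input is true, fuse each column of each block of the gate. Otherwise fuse each row.
\item Fuse each lock clique.
\item For each variable $v$ and each of its lines, fuse the $M$ copies of that line in the phases. Now $X_v$ has $M$ parts. Then fuse $P_v$, and fuse each box in the blocks of the false literal.
\item Process the false gates in topological order, fusing each row of each block.
\end{enumerate}
We claim that, throughout, each part has at most $M$ red neighbors in each group. Every group is a clique or an independent set, so parts of one group are never mixed. Three kinds of pairs of groups are joined by edges.

\emph{The set $X_v$ and a group $Y$ that is $P_v$ or a block of $v$ or $\neg v$.} The coordinates of a part of $X_v$ lie in one line, so that part has at most $M$ neighbors in $Y$. A singleton of $Y$ has $M$ neighbors in $X_v$. A larger part of $Y$ created in Step 1 lies in a line that is already fused in each phase. A larger part created in Step 4 appears when $X_v$ has only $M$ parts. In each case it has edges to at most $M$ parts of $X_v$.

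\emph{A block $B$ of a gate and a block $B'$ of one of its inputs.} Each vertex of $B$ is homogeneous with $B'$. So a mixed pair requires a part of $B$ that is not constant on the coordinate, $a$ or $b$, associated with this input. Steps 2 and 5 create such parts only after $B'$ is reduced. Also, $B$ never has more than $M$ non-singleton parts. The claim holds in both directions.

\emph{A lock clique $U_k$ and a group $Y$ of non-lock vertices.} If $Y$ is a key, a mixed pair requires a non-singleton part of $U_k$. There is at most one such part. It appears in Step 3, when $Y$ is reduced because all outer gates are true. If $Y$ is not a key, a mixed pair requires a part of $Y$ that meets two boxes. There are at most $M$ such parts. They appear in Step 4, when $U_k$ is a single part.

This proves the claim, so all red degrees are at most $10hNM$. After Step 5 each group has at most $M$ parts, and we finish arbitrarily within the same bound.\qed

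\section{Proof of Lemma~\ref{lem:pc}}\label{app:pc}

For fixed $K$ the alphabet is fixed, so Reduction~\ref{red:lc} takes polynomial time.

Suppose that $\sigma$ satisfies all edges. In the pool of $(v,f)$, choose the ticket $\tau(v,f,f(\sigma(v)))$. Then $y(v,S)$ is true whenever $\sigma(v)\in S$. We show by induction on $|T|$ that $z(u,T)$ is strictly true whenever $\sigma(u)\in T$. If $|T|<K$, this holds because $\sigma(v)\in\pi_{uv}(T)$ for every edge $uv$. If $|T|\ge K$, at least $K-1$ of the sets $T\setminus\{a_j\}$ contain $\sigma(u)$. Hence the output is strictly true.

Conversely, suppose that a set of tickets containing no entire pool makes the output laxly true. For each left vertex $u$, start at $z(u,\Sigma)$ and repeatedly pass to a true input of the current promise gate. This yields a nonempty set $T_u$ with $|T_u|<K$ and $z(u,T_u)$ true. Thus $y(v,\pi_{uv}(T_u))$ is true for every edge $uv$.

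Fix a right vertex $v$. There cannot be $\Delta$ pairwise disjoint sets $S_1,\dots,S_\Delta$ among the sets $\pi_{uv}(T_u)$. Otherwise, take a map $f$ with $f(S_i)=\{i\}$ for all $i$. Then every ticket in the pool of $(v,f)$ is true.

Let $\Lambda_v$ be the union of a maximal pairwise disjoint family of the sets $\pi_{uv}(T_u)$. Then $|\Lambda_v|<K\Delta$, and $\Lambda_v$ meets every one of these sets. Label each $u$ uniformly from $T_u$ and each $v$ uniformly from $\Lambda_v$, independently. Each edge is satisfied with probability at least $1/(K^2\Delta)>\delta$. So some labeling satisfies more than a $\delta$ fraction of the edges. The lemma follows from Theorem~\ref{thm:lc}.\qed

\section{Proof of Proposition~\ref{prop:exp}}\label{app:exp}

\subsection*{NO instances}

Suppose that $G$ has a sequence of width $D<2^{K/2}\le2^{r-1}$. Fix $\calP$ from Lemma~\ref{lem:align}. As before, a node is \emph{open} if one of its blocks has at most $D$ parts. By property (b), some echo is open.

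A block of an open node contains a part $Z$ with more than $2^{K/2}$ vertices. So $Z$ is non-constant on more than $K/2$ coordinates. For each such coordinate $j$, every vertex of the source $S_j$ distinguishes two vertices of $Z$. Hence all parts of $S_j$ are red neighbors of $Z$, and $S_j$ has at most $D$ parts. We draw three conclusions.
\begin{itemize}
\item An open buffer or promise gate has an open input.
\item Both inputs of an open AND are open, because each controls only $K/2$ coordinates.
\item An open ticket contains a part that is mixed with more than $K/2$ hubs of its pool.
\end{itemize}

Following the chain of echoes, we see that the output is open. Make exactly the open tickets true. By induction in topological order, every open node is laxly true, and in particular so is the output.

The $K$ hubs of a pool are singleton parts with total red degree at most $KD$. By the third conclusion, the pool has fewer than $2D<\Delta$ open tickets. No pool is entirely true, so the instance is not a NO instance.

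\subsection*{YES instances}

In this appendix, a \emph{group} is a block, a lock clique, or a single hub. Two distinct groups are \emph{linked} if some edge joins them. We now regard a site as including its lock cliques and as lying in the cell of its main node. The construction and $K\ge4$ give the following facts.
\begin{enumerate}[label=(G\arabic*)]
\item A block is linked to at most $K$ sources, $2K$ blocks of nodes that read its node, and $K+4$ lock cliques. A lock clique is linked to at most $3K$ boxes. So every group other than a hub is linked to at most $5K$ groups.
\item A site consists of at most $5K$ groups. Its blocks and cliques are linked to at most $5K$ groups outside it, namely $2K$ sources and $3K$ blocks of reading nodes.
\item Linked groups lie in close cells, except for a hub and a block of a ticket in its pool. Those lie in column $0$, and the ticket is not in a later row than the hub.
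\end{enumerate}

We define what it means to \emph{collapse} a group.
\begin{itemize}
\item Hubs count as collapsed from the start.
\item A block whose sources are all collapsed is collapsed by fusing it.
\item A block whose only uncollapsed source is $S_j$ is collapsed by fusing its half $\{x:x_j=0\}$ and then its half $\{x:x_j=1\}$.
\item A lock clique is collapsed by fusing it, once all keys of its site are collapsed.
\end{itemize}

Fix one ticket per pool so that the output is strictly true. The contraction sequence has three stages.

\emph{Stage 1.} Collapse the blocks of the chosen tickets, and then those of all other strictly true nodes in topological order. At most one source is uncollapsed each time, so this is allowed. All echoes are true, so we can then collapse all lock cliques.

\emph{Stage 2.} For $i=-1,0,\dots,I$, perform the following round, treating nonexistent rows as empty.
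\begin{enumerate}[label=(\alph*)]
\item Collapse the remaining blocks of row $i+2$ in topological order. They belong to main nodes, so their sources are collapsed by the time they are reached.
\item Fuse each site of row $i+1$.
\item Merge each site of row $i$ into the \emph{column part} $C_c$ of its column $c$. The first site to arrive in a column creates $C_c$.
\end{enumerate}

\emph{Stage 3.} Merge $C_0,C_1,\dots$ in this order. By (G3), edges between different column parts join consecutive columns, so this stage has width at most $2$.

It remains to bound the red degrees in Stages 1 and 2. Call a part \emph{loose} if it is a single vertex of a group that is not yet fully collapsed, and \emph{firm} otherwise. Each group meets at most two firm parts at any time.

\begin{lemma}\label{lem:loose}
A loose part has no red neighbor.
\end{lemma}

\begin{proof}
Let $\{x\}$ be loose, in the group $B$, and suppose that $x$ distinguishes two vertices of a part $Z$.

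If $Z$ meets several groups, it was formed in step (b) or (c). By (G3) and step (a), all groups meeting $Z$, and all groups linked to them, are collapsed. Then $x$ has no neighbor in $Z$, a contradiction.

So $Z$ lies in one group $B'$. We have $B'\ne B$, since each group is a clique or an independent set. The vertex $x$ can distinguish two vertices of $B'$ in only two situations. In the first, $B$ is the source $S_j$ of the block $B'$, and the two vertices differ in coordinate $j$. But $B$ is uncollapsed, so the collapse of $B'$ keeps coordinate $j$ constant on $Z$. In the second, $B'$ is a lock clique and $B$ is a key of its site. But keys are collapsed before any merge in $B'$.
\end{proof}

We now count the firm parts to which a firm part $Z$ has an edge. In Stage 2, let $i$ be the current round.

\emph{Case 1: $Z$ lies in one block or lock clique.} By (G1), the count is at most $2(5K+1)$.

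\emph{Case 2: $Z$ is a single hub.} It is linked to at most $K+4\le2K$ cliques and to the blocks of the tickets in its pool. A ticket whose blocks meet firm parts is the chosen ticket, lies in one of the rows $i,i+1,i+2$, or is contained in $C_0$. In Stage 1 only the first possibility occurs. Each row has at most one ticket, so the count is at most $2(2K+4K)+1$.

\emph{Case 3: $Z$ meets several groups of one site and is not a column part.} The site lies in row $i$ or $i+1$, and (G2) accounts for $10K$ groups. If the site contains hubs, the other tickets of their pool lie in earlier rows. At most one of them lies in row $i$, and the rest are contained in $C_0$. The count is at most $2(10K+K)+1$.

\emph{Case 4: $Z$ is a column part $C_c$.} By (G3), its edges go to $C_{c-1}$ and $C_{c+1}$, to already fused sites in rows $i,i+1$ and columns $c-1,c,c+1$, and to hubs. There are at most $6(K+2)$ such sites. Pools occupy consecutive rows, so at most one pool has both a ticket inside $C_0$ and hubs outside it. The count is at most $2+6(K+2)+K$.

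Every count is at most $23K$. Together with Lemma~\ref{lem:loose}, this gives $\tww(G)\le23K$.\qed

\section*{Index of Notation}
\addcontentsline{toc}{section}{Index of Notation}

\begin{description}[itemsep=1pt,font=\normalfont]
\item[$n,\ \tww(G),\ D$] The number of vertices, the twin-width, and the bound on red degrees in the decoding arguments.
\item[$r,\ t,\ U_k,\ \lambda(B)$] The length of the strings in a lock clique, the number of cliques per site, the $k$-th clique, and the label of a box.
\item[$\calP$] The aligned partition of Lemma~\ref{lem:align}.
\item[$N,\ M=2^h,\ Q$] The size of the formula, the number of phases, and the $M\times M$ array.
\item[$X_{v,i},\ X_v,\ P_v$] A phase of $v$, the union of its phases, and the set that limits the size of their parts.
\item[$B_{\nu,j},\ S_j,\ \nu^*$] A block, a source, and the echo of a node $\nu$.
\item[$K,\ \Delta$] The fan-in of a promise gate and the pool size $2^{K/2+1}$.
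\item[$\tau(v,f,i),\ y(v,S),\ z(u,T)$] The tickets and gates of Reduction~\ref{red:lc}.
\item[$w_j,\ (i,c),\ C_c$] A hub, a cell of the layout, and a column part.
\end{description}

\end{document}
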